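# Polynomial and linear transcendence measures for singular points on conics

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We write $H(\alpha)$ for the naive height of an algebraic number $\alpha$, and $h$ for the absolute logarithmic Weil height.

Let $\lambda>1/2$. We call $(\xi,\eta)\in\mathbb R^2$ a *$\lambda$-singular point on a conic* if the following hold:

- $1,\xi,\eta$ are linearly independent over $\mathbb Q$;
- $f(\xi,\eta)=0$ for an irreducible $f\in\mathbb Q[x,y]\setminus\mathbb Q[x]$ of degree 2;
- for every large $X$ there is a non-zero solution in $\mathbb Z^3$ of
$$|x_0|\le X,\qquad |x_0\xi-x_1|\le X^{-\lambda},\qquad |x_0\eta-x_2|\le X^{-\lambda}.\tag{1}$$

Then $\xi$ is transcendental [R3]. The main examples are the points $(\xi,\xi^2)$ with $\xi$ in one of two families. Put $\gamma=(1+\sqrt5)/2$.

- **Extremal numbers** [R1]. Here $\xi$ is neither rational nor quadratic, and (1), with $\eta=\xi^2$ and $X^{-\lambda}$ replaced by a constant times $X^{-1/\gamma}$, has a non-zero solution for all $X\ge1$.
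- **Sturmian continued fractions of bounded type** [BL]. Let $a\ne b$ be positive integers and let $(s_k)_{k\ge0}$ be a bounded sequence of positive integers. Define words $m_0=b$, $m_1=b^{s_0-1}a$, $m_{k+1}=m_k^{s_k}m_{k-1}$. Then $\xi=[0;\lim m_k]$.

**Previous results.** One seeks a bound $|\xi-\alpha|\ge H^{-w(d)}$ for algebraic $\alpha$ of degree at most $d$ and height at most $H$. For the two families, Adamczewski and Bugeaud [AB] obtained $w(d)=\exp(c(\log d)^2(\log\log d)^2)$. For all singular points on conics, Roy [R3] obtained
$$w(d)=\exp(c\log d\,\log\log d).$$
To my knowledge this is the best bound known, even for the Fibonacci continued fraction. The factor $\log\log d$ comes from the quantitative Subspace Theorem, and it is still present in the version of Evertse and Ferretti [EF]. Roy notes that one could expect these $\xi$ to be S-numbers in Mahler's classification, which requires an exponent linear in $d$.

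**New results.** We obtain a polynomial exponent under exactly Roy's hypotheses, and a linear exponent for both families.

**Theorem A.** *Let $(\xi,\eta)$ be a $\lambda$-singular point on a conic. Put $\varepsilon=(2\lambda-1)/10$ and $\tau=\frac32\varepsilon^{-2}\log(1/\varepsilon)$. There is $c>0$ such that*
$$|\xi-\alpha|\ge H^{-c\,d^{\tau}}$$
*for all $d\ge1$, all $H\ge2$, and all algebraic $\alpha$ of degree at most $d$ with $H(\alpha)\le H$.*

**Theorem B.** *Let $\xi$ be an extremal number or a Sturmian continued fraction of bounded type. There is $c>0$ such that, for every $d\ge1$, all but finitely many algebraic numbers $\alpha$ of degree $d$ satisfy*
$$|\xi-\alpha|\ge H(\alpha)^{-cd}.$$
*In particular, $\xi$ is an S-number.*

The last assertion follows from the inequality $w_d\le w_d^*+d-1$ between Mahler's and Koksma's exponents. Linear growth is optimal, since $w_d^*\ge(d+1)/2$ for every real transcendental number [B, Ch. 3]. We do not bound the exceptions in Theorem B, and we do not prove that every singular point on a conic gives an S-number.

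Theorem A rests on a Roth lemma in which the ratio of consecutive degrees is independent of the number of variables (§§2–3). Theorem B is proved independently in §§4–6, by a variant of Mahler's method and a zero estimate. Auxiliary notation and constants are local to each of these two parts.

## 2. A Roth lemma with constant ratio

Let $\|P\|_1$ be the sum of the absolute values of the coefficients of $P$. Derivatives are divided derivatives $\partial^{\mathbf a}=\prod(a_i!)^{-1}(\partial/\partial x_i)^{a_i}$. The *weight* of $\partial^{\mathbf a}$ is $\sum a_i/d_i$.

**Proposition 1.** *Let $0<\varepsilon\le1/2$. Let $d_1,\dots,d_m$ be positive integers with $d_{i+1}<\varepsilon d_i$, and put $\delta=\sum d_i$. Let $0\ne P\in\mathbb Z[x_1,\dots,x_m]$ have degree at most $d_i$ in $x_i$. Suppose that all derivatives of $P$ of weight at most $\varepsilon m$ vanish at $\beta\in\mathbb Q^m$. Then, for some $i$,*
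$$d_i\,h(\beta_i)\le2\varepsilon^{-m}\log\Lambda,\qquad\text{where }\Lambda=\delta^m2^\delta\|P\|_1 .$$

The strategy is that of Faltings' product theorem [F], as developed by Evertse [E] and Rémond [Ré]. Their results need ratios $d_i/d_{i+1}$ growing with $m$. Our gain comes from intersecting $k$ hypersurfaces with the different indices $k\varepsilon,\dots,2\varepsilon,\varepsilon$. The resulting factor $k!$ cancels the one in Bézout's bound.

*Proof.* **Step 1: a complete intersection.** Let $R=\mathbb Q[x_1,\dots,x_m]$ and let $\mathfrak m$ be the maximal ideal of $\beta$. For $0\le j\le m$, let $I_j\subset\mathfrak m$ be generated by the derivatives of $P$ of weight at most $j\varepsilon$. Let $c(j)$ be the height of $I_jR_{\mathfrak m}$. Then $c$ is non-decreasing, $c(0)=1$ and $c(m)\le m$.

Let $k\ge1$ be least with $c(k)\le k$. Then $c(j-1)\ge j$ for $1\le j\le k$, and $c(k)=k$. Choose a prime $\mathfrak p$ of height $k$ with $I_k\subset\mathfrak p\subset\mathfrak m$.

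We choose $f_1,\dots,f_k$ successively so that $(f_1,\dots,f_j)R_{\mathfrak m}$ has height $j$. The minimal primes of $(f_1,\dots,f_{j-1})R_{\mathfrak m}$ have height $j-1$, so none contains $I_{j-1}$. By Bézout's inequality there are at most $\delta^m$ of them. Hence some linear combination $f_j$ of the generators of $I_{j-1}$, with coefficients in $\{0,\dots,\delta^m\}$, avoids them all. We have $\|f_j\|_1\le\Lambda$. All derivatives of $f_j$ of weight at most $\sigma_j=(k-j+1)\varepsilon$ lie in $\mathfrak p$.

The $f_j$ form a system of parameters, hence a regular sequence, in the regular local ring $\mathcal O=R_{\mathfrak p}$. Put $I=(f_1,\dots,f_k)\mathcal O$, and let $\mu$ be the length of $\mathcal O/I$. Choose $g_1,\dots,g_\mu\in\mathbb Z[x_1,\dots,x_m]$ such that the ideals $I+(g_l,\dots,g_\mu)$ form a composition series from $\mathcal O$ to $I$. Then
$$\sum_{l,\mathbf a}c_{l,\mathbf a}\,g_l\,f^{\mathbf a}\ne0\tag{2}$$
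for every finite family of $c_{l,\mathbf a}\in R$, not all zero, whose non-zero members lie outside $\mathfrak p$.

Indeed, for each $\mathbf a$ that occurs, looking at the least $l$ that occurs shows that $\sum_lc_{l,\mathbf a}g_l\notin I$. Since $\operatorname{gr}_I\mathcal O$ is the polynomial ring over $\mathcal O/I$ in the classes of the $f_j$, (2) follows.

**Step 2: bounds for $\mu$.** Let $\Bbbk$ be the residue field of $\mathcal O$, and let $\bar x_i$ be the image of $x_i$ in $\Bbbk$. Call $B\subset\{1,\dots,m\}$ a *basis* if $(\bar x_i)_{i\in B}$ is a transcendence basis of $\Bbbk/\mathbb Q$. Then $|B|=r:=m-k$. Put $d(B)=\prod_{i\notin B}d_i$. We claim that every basis satisfies
$$k!\,\varepsilon^k d(B)\le\mu\le k!\,d(B).\tag{3}$$

By (2), the $g_lf^{\mathbf a}$ with $|\mathbf a|\le N$ are linearly independent over $\mathbb Q[x_i:i\in B]$. Therefore $\mu\binom{N+k}{k}\le\prod_{i\notin B}(Nd_i+O(1))$. Letting $N\to\infty$ gives the upper bound.

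For the lower bound, map $\mathcal O$ to $\Bbbk[[y]]=\Bbbk[[y_i:i\notin B]]$ by $x_i\mapsto\bar x_i+y_i$, where $y_i=0$ for $i\in B$. For $i\notin B$, the minimal polynomial of $\bar x_i$ over $\mathbb Q(\bar x_j:j\in B)$ gives an element of $\mathfrak p$ whose image is $y_i$ times a unit. So the image of $\mathfrak p$ generates the maximal ideal. Consequently the $g_l$ span $\Bbbk[[y]]/(f_1,\dots,f_k)$ over $\Bbbk$.

Give $y_i$ the weight $1/d_i$. The image of $f_j$ has only terms of weight greater than $\sigma_j$. Hence the $g_lf^{\mathbf a}$ with $\sum a_j\sigma_j\le N$ span $\Bbbk[[y]]$ modulo terms of weight greater than $N$. Counting as $N\to\infty$ gives $\mu\ge\sigma_1\cdots\sigma_k\,d(B)$. This proves (3).

**Step 3: a constant coordinate.** Suppose that all $\bar x_i$ are transcendental. Let $B$ and $B'$ be the bases chosen greedily in the orders $1,\dots,m$ and $m,\dots,1$. For $1\le t<m$ put
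$$e_t=|B\cap[1,t]|-|B'\cap[1,t]|=\operatorname{trdeg}(\bar x_1,\dots,\bar x_t)+\operatorname{trdeg}(\bar x_{t+1},\dots,\bar x_m)-r\ \ge0.$$
If $t+1\notin B$, the transcendental element $\bar x_{t+1}$ is algebraic over $\mathbb Q(\bar x_1,\dots,\bar x_t)$, so $e_t\ge1$. Since $1\in B$, there are $k$ such $t$. Thus
$$d(B')/d(B)=\prod_t(d_t/d_{t+1})^{e_t}>\varepsilon^{-k},$$
contradicting (3). So some $\bar x_i$ is algebraic. Its minimal polynomial lies in $\mathfrak p\subset\mathfrak m$, whence $\bar x_i=\beta_i$.

**Step 4: its height.** Fix a basis $B$ and put $q=e^{h(\beta_i)}\in\mathbb Z$. In (2), for $|\mathbf a|\le N$, let each $c_{l,\mathbf a}$ range over the polynomials in the variables $x_j$, $j\in B\cup\{i\}$, with degree less than $Nd_j$ in $x_j$ and coefficients in $\{0,\dots,q-1\}$.

A non-zero integer polynomial in one variable that vanishes at $\beta_i$ has a coefficient of absolute value at least $q$. So the difference of two distinct choices of $c_{l,\mathbf a}$ lies outside $\mathfrak p$. By (2), the resulting sums are all distinct. By (3), the logarithm of their number is at least
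$$\varepsilon^kN^{m+1}d_1\cdots d_m\cdot d_i\,h(\beta_i).$$

Each sum has integer coefficients bounded by $N^{O(1)}\Lambda^N$. Its degree in $x_j$ is at most $2Nd_j+O(1)$ for $j\in B\cup\{i\}$, and at most $Nd_j+O(1)$ otherwise. So the same logarithm is at most
$$(2^{r+1}+o(1))N^{m+1}d_1\cdots d_m\log\Lambda .$$
Since $2^{r+1}\varepsilon^{-k}\le2\varepsilon^{-m}$, the proposition follows. ∎

## 3. Proof of Theorem A

We use Roy's analysis of minimal points.

**Lemma 2** ([R3, §3]). *Let $\theta>(1-\lambda)/(2\lambda-1)$. There is an increasing unbounded sequence $(Y_n)$, with $Y_{n+1}\le Y_n^\theta$, having the following property. For each $X=Y_n$, system (1) has two independent integer solutions, and the primitive integer equation of the plane they span has a coefficient of absolute value at least $X^{1/4}$.*

In the notation of [R3], the $Y_n$ are the numbers $X_{j+1}$ with $j\in I$ large, and the solutions are $\mathbf x_j,\mathbf x_{j+1}$. For consecutive large $i<j$ in $I$, Lemmas 4–6 there give $X_{j+1}<X_{i+1}^\theta$ and
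$$H(W_j)^2\ge H(W_i)H(W_j)\ge X_j\gg X_{j+1}^\lambda.$$

Every admissible $\theta$ must exceed 1, so $\lambda\le2/3$. We take $\theta=1/\varepsilon$, and note that
$$(1+\lambda)(\tfrac13+\varepsilon)-\lambda+\lambda\varepsilon=(2\lambda-\tfrac73)\varepsilon\le-\varepsilon.\tag{4}$$

The rest of the proof is Schmidt's method [S, Ch. VI], with Proposition 1 in place of Roth's lemma. The constants $c_i\ge1$ depend only on $\xi,\eta,f,\lambda$, and $c_0$ is chosen last, sufficiently large.

We may assume that $|\xi-\alpha|$ is less than a small constant. Linear independence of $1,\xi,\eta$ gives $\partial_yf(\xi,\eta)\ne0$. So there is a root $\beta$ of the non-zero polynomial $f(\alpha,y)$ with $|\eta-\beta|\le c_1|\xi-\alpha|$. Then
$$[\mathbb Q(\alpha,\beta):\mathbb Q]\le2d,\qquad h(\alpha)+h(\beta)\le c_2\log H.$$

Put $m=\lceil\log(4d)/(2\varepsilon^2)\rceil$. Let $X_1$ be the first $Y_n$ with $\log X_1\ge c_0\varepsilon^{-m}\log H$. Let $X_{j+1}$ be the first $Y_n$ with $\log X_{j+1}>\varepsilon^{-1}\log X_j$. Then
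$$\log X_m\le c_0\varepsilon^{-3m}\log H\le c_0\varepsilon^{-3}(4d)^\tau\log H .$$
It therefore suffices to prove that $c_1|\xi-\alpha|>X_m^{-2}$.

Suppose not. For $1\le j\le m$, the two solutions $\mathbf u_j,\mathbf v_j$ attached to $X_j$ then satisfy
$$|x_0|\le X_j,\qquad|x_1-\alpha x_0|\le 2X_j^{-\lambda},\qquad |x_2-\beta x_0|\le2X_j^{-\lambda}.$$
Let $T\to\infty$ with everything else fixed. Put $d_j=\lfloor T/\log X_j\rfloor$ and $\delta=\sum d_j$. For large $T$,
$$d_{j+1}<\varepsilon d_j,\qquad\delta\log H\le2\varepsilon^mT/c_0.\tag{5}$$

**The auxiliary polynomial.** We seek a non-zero integer polynomial $P$, homogeneous of degree $d_j$ in each block $\mathbf x_j=(x_{j0},x_{j1},x_{j2})$. When written in the variables $x_{j0}$, $x_{j1}-\alpha x_{j0}$, $x_{j2}-\beta x_{j0}$, it should contain only monomials whose exponents $b_j$ of $x_{j0}$ satisfy
$$\sum_jb_j/d_j\le(\tfrac13+\varepsilon)m.\tag{6}$$

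For a uniformly random monomial, the $b_j/d_j$ are independent, lie in $[0,1]$, and have mean $1/3$. By Hoeffding's inequality, (6) excludes a proportion at most $e^{-2\varepsilon^2m}\le1/(4d)$ of the $N\le3^\delta$ monomials. Each excluded monomial gives a linear equation over $\mathbb Q(\alpha,\beta)$ of height at most $\delta(\log2+h(\alpha)+h(\beta))$.

We apply the Bombieri–Vaaler form of Siegel's lemma [BG, Thm. 2.9.19]: $M$ homogeneous linear equations of height at most $h_0$, over a number field of degree at most $D$, in $N\ge2DM$ unknowns, have a non-zero solution in $\mathbb Z^N$ bounded by $\sqrt N e^{h_0}$. This gives $P$ with $\log\|P\|_1\le c_3\delta\log H$.

**Vanishing on the planes.** Let $Q$ be a derivative of $P$ of order $e_j$ in $\mathbf x_j$, where $\sum e_j/d_j\le\varepsilon m$. In the new variables its monomials still satisfy (6). Substitute $\mathbf x_j=z_j\mathbf u_j+z_j'\mathbf v_j$. On the torus $|z_j|=|z_j'|=1$, (4) and (5) give
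$$\begin{aligned}\log|Q|&\le c_4\delta\log H+\max\sum_j\big(b_j-\lambda(d_j-e_j-b_j)\big)\log X_j\\&\le c_4\delta\log H-\varepsilon mT+o(T)<0.\end{aligned}$$
An integer polynomial of modulus less than 1 on the unit torus is zero. So $Q$ vanishes on the product of the planes $\langle\mathbf u_j,\mathbf v_j\rangle$.

**Reduction to Proposition 1.** Renumber the coordinates in each block so that the $j$-th plane has primitive equation
$$a_jx_{j0}+a_j'x_{j1}+a_j''x_{j2}=0,\qquad |a_j|\ge X_j^{1/4}.$$
The denominators of $a_j'/a_j$ and $a_j''/a_j$ have least common multiple $|a_j|$. So we may also assume that $r_j=-a_j'/a_j$ satisfies $h(r_j)\ge\frac18\log X_j$.

The derivatives of $P$ in $x_{10},\dots,x_{m0}$ of weight at most $\varepsilon m$ vanish at $\mathbf x_j=(r_j-tz_ja_j''/a_j,\,1,\,tz_j)$, for all $t$ and $z_j$. Let $P^*$ be the part of $P$ of lowest total degree $\nu$ in $x_{12},\dots,x_{m2}$. Taking coefficients of $t^\nu$ shows that the same derivatives of $P^*$ vanish at $\mathbf x_j=(r_j,1,z_j)$.

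Set all $x_{j1}=1$ in $P^*$, and take a non-zero coefficient of a monomial in the $x_{j2}$. This is a polynomial in the $x_{j0}$, of norm at most $\|P\|_1$, to which Proposition 1 applies at $(r_1,\dots,r_m)$. With (5) we obtain
$$T/8\le c_5\varepsilon^{-m}\delta\log H+o(T)\le2c_5T/c_0+o(T).$$
This is false for $c_0>16c_5$. Theorem A follows. ∎

## 4. Matrix recurrences and Theorem B

For a $2\times2$ matrix $M$ put
$$P_M(X)=(X,-1)\,M\,{}^t(1,X).$$
This polynomial is linear in $M$, and it is zero exactly when $M$ is scalar. It equals $\det(M\mathbf e,\mathbf e)$ with $\mathbf e={}^t(1,X)$.

For a pair $(A,B)$ in $\mathrm{SL}_2$, write
$$x=\operatorname{tr}A,\quad y=\operatorname{tr}B,\quad z=\operatorname{tr}AB,\quad K=A^{-1}B^{-1}AB,\quad \kappa=2+\operatorname{tr}K.$$
We have $\det(AB-BA)=4-\kappa$, and Fricke's identity
$$x^2+y^2+z^2-xyz=\kappa.\tag{7}$$

Consider the steps
$$\mathrm I:(A,B)\mapsto(A,AB),\qquad\mathrm{II}:(A,B)\mapsto(AB,A).$$
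Step I preserves $K$ and step II inverts it. They send $(x,y,z)$ to $(x,z,xz-y)$ and $(z,x,xz-y)$ respectively. Both maps are automorphisms of the irreducible cubic surface $S$ defined by (7).

Let $W_{k+1}=W_k^{s_k}W_{k-1}$ for $k\ge1$. One passes from $(W_k,W_{k-1})$ to $(W_{k+1},W_k)$ by $s_k-1$ steps I followed by one step II. We call the sequence of all the pairs so obtained the *chain*.

**Theorem C.** *Let $\xi$ be real and transcendental, let $(s_k)$ be a bounded sequence of positive integers, and let $W_0,W_1\in\mathrm{SL}_2(\overline{\mathbb Q})$. Assume that:*

*(a) $\det(W_1W_0-W_0W_1)\ne0$;*

*(b) along the chain, $|x|,|y|\to\infty$ and $\liminf|z/(xy)|>0$;*

*(c) along the chain, $P_A(\xi)\to0$ and $P_B(\xi)\to0$.*

*Then the conclusion of Theorem B holds for $\xi$.*

### Theorem C implies Theorem B

*Sturmian continued fractions.* Let $W_k$ be the image of $m_k$ under the morphism sending a letter $n$ to $\sqrt{-1}\begin{pmatrix}n&1\\1&0\end{pmatrix}$. The determinant in (a) is $(a-b)^2\neq0$.

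For $k\ge2$ and $0\le j\le s_k$, the word $m_k^jm_{k-1}$ is a prefix of the infinite word. Its image is therefore a power of $\sqrt{-1}$ times $\begin{pmatrix}q_n&q_{n-1}\\p_n&p_{n-1}\end{pmatrix}$, where $p_n/q_n$ are the convergents of $\xi$. This gives (c).

The traces of these non-negative matrices lie between $q_n$ and $2q_n$. Their upper left entries are supermultiplicative. This gives (b).

*Extremal numbers.* By [R2, Prop. 3.1], there is an unbounded sequence of symmetric integer matrices $\mathbf x_i$ with
$$\|\mathbf x_{i+1}\|\asymp\|\mathbf x_i\|^\gamma,\qquad\|(\xi,-1)\mathbf x_i\|\asymp\|\mathbf x_i\|^{-1},\qquad|\det\mathbf x_i|\asymp1 .$$
Moreover, $\mathbf x_{i+2}$ is proportional to $\mathbf x_{i+1}M_{i+1}\mathbf x_i$ for large $i$. Here $M_i$ is alternately $M$ and ${}^tM$, for a non-singular integer matrix $M$ that is neither symmetric nor skew-symmetric.

After dropping initial terms, suitable multiples $W_i\in\mathrm{SL}_2(\overline{\mathbb Q})$ of $\mathbf x_iM_i$ satisfy $W_{i+2}=W_{i+1}W_i$. The scalar factors have modulus $\asymp1$, so (c) holds.

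Since $(1,\xi)M\,{}^t(1,\xi)\ne0$, we have $|\operatorname{tr}W_i|\asymp\|\mathbf x_i\|$. Then (b) follows from $\gamma^2=\gamma+1$.

Finally, $\mathbf y=\mathbf x_{i+1}M_{i+1}\mathbf x_i$ is symmetric, so it equals $\mathbf x_iM_i\mathbf x_{i+1}$. Thus $W_{i+1}W_i-W_iW_{i+1}$ is a non-zero multiple of the invertible matrix $\mathbf y(M-{}^tM)$. This gives (a). ∎

### Growth of the traces

Assume now the hypotheses of Theorem C. Let $\mathbb K$ be a number field, of degree $D$, containing the entries of $W_0$ and $W_1$. We consider only pairs far along the chain.

Put $u=1/x$ and $v=1/y$. By (7) and (b),
$$z=xy\,G(u,v),\qquad G=\tfrac12\Big(1+\sqrt{1-4u^2-4v^2+4\kappa u^2v^2}\Big).\tag{8}$$
Here $G$ is a convergent power series over $\mathbb K$ with constant term 1. Hence $\ell_k=\log|\operatorname{tr}W_k|$ satisfies
$$\ell_{k+1}=s_k\ell_k+\ell_{k-1}+o(1).$$

Define $q_0=q_1=1$ and $q_{k+1}=s_kq_k+q_{k-1}$. Comparing $\ell_k\pm1$ with this recurrence gives $\ell_k\asymp q_k$. Since $h(MN)\le h(M)+h(N)+\log2$ for the affine heights of matrices, we also have $h(W_k)\ll\ell_k$.

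The ratios $\ell_k/\ell_{k-1}$ are bounded and eventually at least 1. Each of their limit points has the form $s+1/t$, with $s$ a positive integer and $t$ a limit point. So each limit point has an infinite continued fraction and is irrational.

Suppose that $\ell_{k-1}/\ell_k\to\vartheta$ along a subsequence. Give $u^iv^j$ the *weight* $i+\vartheta j$. Distinct monomials have distinct weights. So a non-zero Laurent polynomial $E$ of least weight $\omega$ satisfies
$$|E(u,v)|=e^{-(\omega+o(1))\ell_k}\tag{9}$$
at the pairs $(W_k,W_{k-1})$ of this subsequence. In particular, a fixed non-zero polynomial vanishes at only finitely many of the points $(\operatorname{tr}W_k,\operatorname{tr}W_{k-1})$.

### The two main propositions

Let $Q$ be a polynomial in three variables, of degree at most $n$ in each. Put
$$Q[A,B]=P_B^{\,n}\;Q(\operatorname{tr}A,\operatorname{tr}B,P_A/P_B),$$
which is a polynomial in $X$. Let $F_L$ be the Fibonacci numbers, with $F_1=F_2=1$.

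**Proposition 3.** *There are $c_1>0$ and $n_0$ with the following property. For every $n\ge n_0$ and every infinite set $\mathcal K$ of indices, there is a non-zero $Q$ over $\mathbb K$, of degree at most $n$ in each variable, such that*
$$|Q[W_k,W_{k-1}](\xi)|\le\exp(-c_1n^2\ell_k)$$
*for infinitely many $k\in\mathcal K$.*

**Proposition 4.** *There is an absolute constant $c_2$ with the following property. Fix $\kappa\ne4$, $L\ge2$, positive integers $s_1,\dots,s_{2L}$, and non-zero complex polynomials $Q_0,Q_1$ of degree at most $n$ in each variable. Then there is a non-zero $\psi\in\mathbb C[x,y]$ such that, whenever $(W_1,W_0)\in\mathrm{SL}_2(\mathbb C)^2$ has invariant $\kappa$ and $\psi(\operatorname{tr}W_1,\operatorname{tr}W_0)\ne0$, the polynomials*
$$Q_0[W_1,W_0]\quad\text{and}\quad Q_1[W_{2L+1},W_{2L}]$$
*have at most $c_2n/F_L$ common roots $\alpha$ with $P_K(\alpha)\ne0$.*

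These are proved in §5 and §6.

### Proof of Theorem C

We shall choose integers $C_1\ge n_0$ and $L\ge2$, and then $c$, all independent of $d$. Fix $d$ and put $n=C_1d$. Suppose that infinitely many $\alpha$ of degree $d$ satisfy $|\xi-\alpha|<H^{-cd}$, where $H=H(\alpha)$.

For each such $\alpha$ of large height, let $k$ be least with $d\ell_k\ge\log H$. For $j\in\{k,k+2L\}$ we have
$$\log H\le d\ell_j\le C(L)\log H,\qquad h(\alpha)\le2\ell_j .$$
Pass to an infinite subset of the $\alpha$ on which $s_k,\dots,s_{k+2L-1}$ are fixed. Applying Proposition 3 twice, we may also assume that fixed polynomials $Q_0$ and $Q_1$ satisfy its conclusion at $j=k$ and $j=k+2L$ respectively.

Let $\zeta$ be either of the two numbers $Q_i[W_j,W_{j-1}](\alpha)$. It is the value of a fixed polynomial of degree $O(n)$ at $\alpha$ and the entries of $W_j,W_{j-1}$. So, for large $H$, it has height $O(n\ell_j)$ and degree at most $Dd$. If $\zeta\ne0$, Liouville's inequality and the mean value inequality give
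$$e^{-C_2dn\ell_j}\le|\zeta|\le e^{-c_1n^2\ell_j}+e^{C_2n\ell_j}H^{-cd},$$
with $C_2$ independent of $d,n,L,c$.

Choose $C_1>C_2/c_1$. Then choose $L$ with $F_L>c_2C_1D$, and finally $c>2C_1C_2C(L)$. The last display now fails for large $H$. So both polynomials vanish at $\alpha$, and hence at all its conjugates over $\mathbb K$. There are at least $d/D>c_2n/F_L$ of these.

We have $K\ne I$ by (a). Also $K\ne-I$, since otherwise $B^{-1}AB=-A$ and $x=0$. Thus $P_K\in\mathbb K[X]$ is non-zero, and it is constant up to sign along the chain. For large $H$ it vanishes at none of these conjugates. Also $\psi(\operatorname{tr}W_k,\operatorname{tr}W_{k-1})\ne0$ by (9). This contradicts Proposition 4, applied to $(W_k,W_{k-1})$. ∎

## 5. Proof of Proposition 3

The construction is in the spirit of Mahler's method for chains of functional equations [LP]. The key point is that the relevant exponents lie in a thin strip, so that few linear conditions are needed.

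**Step 1: expansions.** Write $p(M)=P_M(\xi)$. This is non-zero for the matrices far along the chain, since they are not scalar and $\xi$ is transcendental. For a pair $(A,B)$ put
$$f=p(A)/p(B),\qquad g=p(AB)/p(B),\qquad w=1/z=uv/G(u,v).$$
Let primes refer to the next pair. Cayley–Hamilton gives $A^2B=xAB-B$ and $ABA=zA+B-yI$. Hence, according to the type of the step,
$$\mathrm I:\quad g=\frac u{1-ug'},\quad f=f'g;\qquad\qquad\mathrm{II}:\quad f=\frac{-w}{1-wg'},\quad g=f'f.\tag{10}$$

Far along the chain, $\rho=\max(|u|,|v|)$ is non-increasing and $|w|\le\rho\le1/4$. The maps $(f',g')\mapsto(f,g)$ in (10) then send the closed unit bidisc to itself, with Lipschitz constant at most $2\rho$.

By (c), $\max(|p(A)|,|p(B)|,|p(AB)|)$ tends to zero, so it decreases strictly at infinitely many steps. Since $A$ and $AB$ belong to the next pair, the maximum before such a step is $|p(B)|$. Thus $|f|,|g|\le1$ infinitely often. By (10), this holds for all pairs far along the chain. In particular, $|p(B)|$ is non-increasing.

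Now start with $(0,0)$ in place of $(f,g)$ at the pair $j$ steps ahead, and apply (10) $j$ times. This shows that $f$ and $g$ agree, up to $O_j(\rho^j)$, with polynomials in $\mathbb K[u,v]$ that depend only on the types of the next $j$ steps.

**Step 2: passing to a later pair.** Below, the constant $C$ and the constants in $O(n)$ and $O(n^2)$ do not depend on $n$.

For large $k\in\mathcal K$, let $k'$ be least with $\ell:=\ell_{k'}\ge n\ell_k$. Then $\ell=O(n)\,\ell_k$, and $k'-k$ is bounded in terms of $n$. From now on, $x,y,z,u,v,f,g$ refer to the pair $(A,B)=(W_{k'},W_{k'-1})$.

We claim that $W_k$ and $W_{k-1}$ are words of length $O(n)$ in $A^{\pm1},B^{\pm1}$. Put
$$T_j=\begin{pmatrix}s_j&1\\1&0\end{pmatrix},\qquad \Omega=T_{k'-1}\cdots T_k.$$
The matrix $\Omega$ sends ${}^t(q_k,q_{k-1})$ to ${}^t(q_{k'},q_{k'-1})$. So its entries are at most $q_{k'}/q_{k-1}=O(n)$. By the relation $W_{j-1}=W_j^{-s_j}W_{j+1}$, the lengths of $W_{k-1}$ and $W_k$ are bounded by the entries of
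$$T_k\cdots T_{k'-1}\,{}^t(1,1)={}^t\Omega\;{}^t(1,1).$$
This proves the claim.

By Cayley–Hamilton, the $\mathbb Z[x,y,z]$-span of $I,A,B,AB$ is stable under multiplication by $A^{\pm1}$ and $B^{\pm1}$. Each such multiplication raises the degrees of the coefficients by a bounded amount. Hence the four numbers
$$\operatorname{tr}W_k,\qquad\operatorname{tr}W_{k-1},\qquad\pi_1=p(W_k)/p(B),\qquad\pi_0=p(W_{k-1})/p(B)$$
are integer polynomials of degree $O(n)$ in $x,y,z,f,g$.

By (8) and Step 1, for $0\le a,b,c\le n$ we can therefore write
$$m_{abc}:=(\operatorname{tr}W_k)^a(\operatorname{tr}W_{k-1})^b\,\pi_1^c\,\pi_0^{n-c}=E_{abc}(u,v)+O_n(e^{-n\ell}).\tag{11}$$
Here $E_{abc}$ is a Laurent polynomial over $\mathbb K$ in which all exponents are at least $-Cn^2$. For fixed $n$, it depends only on $k'-k$ and on boundedly many of $s_k,s_{k+1},\dots$.

We have $1\le|\pi_0|\le e^{O_n(\ell)}$. Passing to an infinite subset of $\mathcal K$, we may assume that the $E_{abc}$ are fixed and that
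$$\ell_{k'-1}/\ell\to\vartheta,\qquad-n\log|\pi_0|/\ell\to\omega\le0.$$
The number $\vartheta$ is irrational and has a positive lower bound independent of $n$.

**Step 3: linear algebra.** Since $|\pi_1|\le|\pi_0|$ and $n\ell_k\le\ell$, we have $|m_{abc}|\le|\pi_0|^ne^{2\ell}$. By (9) and (11), every monomial of every $E_{abc}$ has weight at least $\omega-2$.

Let $0<c_0\le1$. Consider the monomials $u^iv^j$ with $i,j\ge-Cn^2$ and weight in $[\omega-2,\,\omega+c_0n]$. There are $O(n^2)$ possible values of $j$, because $\vartheta j\le n+Cn^2$. For each $j$ there are at most $c_0n+3$ values of $i$. For a small fixed $c_0$ and all $n\ge n_0$, there are therefore fewer than $(n+1)^3$ such monomials.

Hence there are $\lambda_{abc}\in\mathbb K$, not all zero, such that $\sum\lambda_{abc}E_{abc}$ has no monomial of weight at most $\omega+c_0n$. Put $Q=\sum\lambda_{abc}X_1^aX_2^bX_3^c$. Using (11), $\omega+c_0n\le n$ and $|p(W_{k-1})|\le1$, we get
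$$|Q[W_k,W_{k-1}](\xi)|=|p(W_{k-1})|^n\,|\pi_0|^{-n}\Big|\sum\lambda_{abc}m_{abc}\Big|\le e^{-(c_0n-o(1))\ell}.$$
Since $\ell\ge n\ell_k$, we may take $c_1=c_0/2$. ∎

## 6. Proof of Proposition 4

Choose $\mu$ with $\mu+\mu^{-1}=\kappa-2$. Then $\mu\ne1$. Put
$$K_0=\begin{pmatrix}\mu&1\\0&\mu^{-1}\end{pmatrix},\qquad\mathcal B=\{(A,B)\in\mathrm{SL}_2(\mathbb C)^2:AB=BAK_0\}\subset\mathbb A^8 .$$
The traces $(x,y,z)$ map $\mathcal B$ to $S$. The map $\Phi:(W_1,W_0)\mapsto(W_{2L+1},W_{2L})$ is an automorphism of $\mathcal B$ lying over an automorphism of $S$.

**Lemma 5.** *Let $Y\subset\mathcal B$ be an irreducible surface that maps dominantly to $S$ with degree $e$. Then*
$$\deg Y+\deg\Phi(Y)\ge F_L\,e/80.$$

### Lemma 5 implies Proposition 4

Put $\mathbf e_0={}^t(0,1)$. Let $R_i(A,B)$ be obtained from $Q_i[A,B]$ by replacing each $P_M$ with $\det(M\mathbf e_0,\mathbf e_0)$. It is a polynomial of degree at most $3n$ on $\mathbb A^8$. Let $V\subset\mathcal B$ be defined by $R_0=R_1\circ\Phi=0$.

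Take a pair with invariant $\kappa$ and commutator $K$. Since $\kappa\ne4$, the pair is irreducible. Classically, it is then determined up to conjugacy by $(x,y,z)$, and only scalars commute with both of its matrices.

For each line $\mathbb C\mathbf e$ that is not an eigenline of $K$, exactly one element of $\mathrm{PGL}_2(\mathbb C)$ conjugates $K$ to $K_0$ and sends $\mathbb C\mathbf e$ to $\mathbb C\mathbf e_0$. Conjugating the pair by it gives a bijection between these lines and the fibre of $\mathcal B$ over $(x,y,z)$. The common roots to be counted correspond to distinct points of $V$ in this fibre.

Since $A$ and $B$ do not commute, $P_A$ and $P_B$ are linearly independent. So each set $\mathcal B\cap\{R_i=0\}$ has finite fibres over a dense open subset of $S$. It follows that every component $Y$ of $V$ dominating $S$ is a surface and a component of $\mathcal B\cap\{R_0=0\}$. Likewise $\Phi(Y)$ is a component of $\mathcal B\cap\{R_1=0\}$.

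The variety $\mathcal B$ is defined by six quadrics. By Bézout's inequality, $\sum\deg Y$ and $\sum\deg\Phi(Y)$ are each at most $192n$. Lemma 5 then gives $\sum e(Y)\le c_2n/F_L$.

Outside a proper closed subset of $S$, the fibres of $V$ have at most $\sum e(Y)$ points. That subset lies in the zero set of some non-zero $\psi(x,y)$. ∎

### Proof of Lemma 5

Regard $W_0,\dots,W_{2L+1}$ as matrices over $\mathbb C(Y)$. For a prime divisor $\Gamma$ on a smooth projective model of $Y$, put $|t|=\exp(-\operatorname{ord}_\Gamma t)$. Let $\|M\|$ be the largest absolute value of an entry of $M$. For rational functions $t_0,\dots,t_r$, not all zero, define the divisor
$$[t_0,\dots,t_r]=\sum_\Gamma\big(\log\max_i|t_i|\big)\,\Gamma .$$
We choose the model so that the finitely many maps $(t_0:\dots:t_r)$ used below are morphisms. Each such divisor then represents the pull-back of a hyperplane, and so is nef.

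For $0\le k\le2L$ and $(A,B)=(W_{k+1},W_k)$, put
$$Z_k=[1,x,y,z],\qquad E_k=[\text{entries of }A,\ B,\ AB].$$
Since $S$ is a cubic surface, $Z_k^2=3e$. Since $\|M\|\ge\max(1,|\operatorname{tr}M|)$ on $\mathrm{SL}_2$, we have $E_k\ge Z_k$. Also $E_k\le2\,[1,\text{entries of }A,B]$, so
$$E_0^2\le4\deg Y,\qquad E_{2L}^2\le4\deg\Phi(Y).\tag{12}$$

**Claim 1.** *The $\mathbb Q$-divisor $\Theta=(2/F_L)(Z_0+Z_{2L})-Z_L$ is effective. Each of its components $\Gamma$ satisfies $Z_0\cdot\Gamma=0$ or $Z_{2L}\cdot\Gamma=0$.*

Fix $\Gamma$. Write $t_M=\operatorname{tr}M$ and $\tau(M)=\log\max(1,|t_M|)$. For a pair $(M,N)$ with invariant $\kappa$, the traces of $MN$ and $M^{-1}N$ are the roots of
$$T^2-t_Mt_NT+t_M^2+t_N^2-\kappa.$$
The Newton polygon gives
$$\{\tau(MN),\tau(M^{-1}N)\}=\{\tau(M)+\tau(N),\ |\tau(M)-\tau(N)|\}.\tag{13}$$
By induction along the chain, there are therefore integers $\phi_k$ with
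$$\phi_{k+1}=s_k\phi_k+\phi_{k-1},\qquad\tau(W_k)=|\phi_k|,\qquad\tau(W_{k+1}W_k)=|\phi_{k+1}+\phi_k|.$$

Put $m=\max(|\phi_L|,|\phi_{L+1}|)$. The coefficient of $\Gamma$ in $Z_L$ is at most $2m$. If $m=0$, then $\Gamma$ occurs in no $Z_k$. Suppose $m>0$.

- If $\phi_L\phi_{L+1}\ge0$, the recurrence gives $|\phi_{2L+1}|\ge F_Lm$ and $\phi_{2L}\phi_{2L+1}>0$. At $k=2L$, the function $z$ has a strictly larger pole along $\Gamma$ than $1,x,y$. So $(1:x:y:z)$ contracts $\Gamma$, and $Z_{2L}\cdot\Gamma=0$.
- If $\phi_L\phi_{L+1}<0$, the backward recurrence gives $|\phi_0|\ge F_Lm$, $|\phi_0|>|\phi_1|$ and $\phi_0\phi_1<0$. At $k=0$, the function $y$ has a strictly larger pole than $1,x,z$. So $Z_0\cdot\Gamma=0$.

In both cases the coefficient of $\Gamma$ in $\Theta$ is non-negative. This proves Claim 1.

**Claim 2.** *The effective divisor $\Delta=E_k-Z_k$ does not depend on $k$.*

Fix $\Gamma$, and let $(M,N)$ have commutator $K_0^{\pm1}$. Constant matrices preserve norms, so $\|MN\|=\|NM\|$. Write $\{U,V\}=\{MN,M^{-1}N\}$ with $\|U\|\ge\|V\|$. From $t_MN=MN+M^{-1}N$ and $t_NM=NM+N^{-1}M$ we get
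$$|t_M|\,\|N\|\le\|U\|,\qquad|t_N|\,\|M\|\le\|U\|,\tag{14}$$
with equality in both if $\|U\|>\|V\|$. In all cases, therefore,
$$|t_N|\,\|M\|\le\max(\|V\|,\ |t_M|\,\|N\|).\tag{15}$$

For a triple of matrices, consider the ratio
$$\frac{\max(\text{norms})}{\max(1,|\text{traces}|)}.$$
We show that $\{M,N,U\}$ and $\{M,N,V\}$ have the same ratio. Applied to $(M,N)=(A,AB)$, this shows that the ratio of $\{A,B,AB\}$ is unchanged by steps I and II, which is the claim. By symmetry we may assume $\|M\|\ge\|N\|$.

Suppose first that $\|U\|\le\|M\|$. Then (14) gives $\tau(N)=0$, and (13) gives $\tau(U)=\tau(V)=\tau(M)$. The two ratios are equal.

Suppose now that $\|U\|>\|M\|$. The function $(M_1,M_2)\mapsto\log\|M_1^{-1}M_2\|$ is half the distance between the corresponding vertices of the Bruhat–Tits tree [Se, Ch. II]. The four-point inequality for $I,MN,M,N$ gives
$$\|U\|\,\|V\|\le\max(\|M\|\,\|N^{-1}MN\|,\ \|N\|^2)=\|M\|^2,$$
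because $N^{-1}MN=MK_0^{\pm1}$. So $\|V\|<\|M\|<\|U\|$. Equality in (14) gives
$$\|U\|=|t_M|\,\|N\|=|t_N|\,\|M\|,\qquad\text{hence}\quad |t_M|\ge|t_N|>1.$$

The pair $(M,V)$ has the same commutator as $(M,N)$, and $N$ is one of $M^{\pm1}V$. Applying (15) to this pair gives
$$|t_V|\,\|M\|\le\max(\|N\|,\ |t_M|\,\|V\|)\le|t_M|\,\|M\|.$$
So $|t_V|\le|t_M|$, and (13) forces $|t_U|=|t_Mt_N|$. Both ratios equal $\|M\|/|t_M|$. This proves Claim 2.

By Claims 1 and 2, each component $\Gamma$ of $\Theta$ satisfies $\Delta\cdot\Gamma=E_k\cdot\Gamma\ge0$ for $k=0$ or $k=2L$. Hence $\Delta\cdot\Theta\ge0$. Also $\Delta\cdot Z_k\le E_k\cdot Z_k\le E_k^2$. With (12), we obtain
$$0\le\delta:=\Delta\cdot Z_L\le\frac8{F_L}\big(\deg Y+\deg\Phi(Y)\big).\tag{16}$$

It remains to show that $\delta\ge e/10$. Take $(A,B)=(W_{L+1},W_L)$, and write $Z=Z_L$ and $E=E_L$. The commutator $K=K_0^{\pm1}$ is upper triangular, with upper left entry $\nu=\mu^{\pm1}$. Let $a,b,c$ be the lower left entries of $A,B,AB$.

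**Claim 3.** *The functions $a,b,c$ are non-zero. The nef divisor $J=[a,b,c]$ satisfies $J^2\le e$ and $Z-3\Delta\le J\le E$.*

We have
$$AK=B^{-1}AB,\qquad BK^{-1}=A^{-1}BA,\qquad ABK^{-1}=BA.$$
So each $M\in\{A,B,AB\}$ satisfies $\operatorname{tr}(MK_0^{\pm1})=t_M$ for one choice of sign. Since $\mu\neq1$, this is a linear relation among the entries $m_{11},m_{22},m_{21}$ with three non-zero constant coefficients. If $m_{21}=0$, this relation and $m_{11}m_{22}=1$ would make $t_M$ constant. That is impossible, since $Y$ dominates $S$.

Direct expansion shows that, for all $M,N\in\mathrm{SL}_2$,
$$(MN)_{21}(NM)_{21}=m_{21}^2+n_{21}^2+t_{MN}\,m_{21}n_{21}.$$
Applying this to $(A,B)$, $(B^{-1},AB)$ and $(A^{-1},BA)$ gives
$$c^2/\nu=a^2+b^2+zab,\qquad\nu a^2=b^2+c^2-xbc,\qquad b^2/\nu=a^2+c^2/\nu^2-yac/\nu .$$
So $x,y,z\in\mathbb C(a/c,b/c)$, and therefore
$$J^2=[\mathbb C(Y):\mathbb C(a/c,b/c)]\le e.$$

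Clearly $J\le E$. For the lower bound, fix $\Gamma$.

Suppose that $\Gamma$ occurs in $Z$. Take $M\in\{A,B,AB\}$ with $|t_M|>1$ maximal. If $|m_{21}|<|t_M|$, the linear relation forces $|m_{11}|=|m_{22}|\ge|t_M|$, and so $|m_{12}m_{21}|\ge|t_M|^2$. Thus $|m_{21}|\ge|t_M|^2/\|M\|$. This last inequality is trivial if $|m_{21}|\ge|t_M|$. Hence $J\ge2Z-E=Z-\Delta$ along $\Gamma$.

Suppose that $\Gamma$ does not occur in $Z$. The non-zero constant $\det(AB-BA)$ is a quartic form in the entries of $A$ and $B$, and this form vanishes identically when $a=b=0$. Hence $J+3E\ge0$ along $\Gamma$, that is, $J\ge Z-3\Delta$ there. This proves Claim 3.

**Conclusion.** We have $Z^2=3e$ and $E\cdot Z=3e+\delta$. The Hodge index theorem gives
$$E^2\le(3e+\delta)^2/(3e).$$
By Claim 3, $J\cdot Z\ge3e-3\delta$ and $J\cdot E\le E^2$. Hence
$$J\cdot\Delta\le E^2-J\cdot Z\le5\delta+\delta^2/(3e).$$
Since $J$ is nef,
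$$e\ge J^2\ge J\cdot Z-3J\cdot\Delta\ge3e-18\delta-\delta^2/e .$$
This forces $\delta\ge e/10$. Together with (16), it proves Lemma 5, and completes the proofs of Theorems C and B. ∎
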